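# The simple Lie superalgebras of algebraic supergroups in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple Lie superalgebras with nonzero odd part that occur as composition factors of Lie superalgebras of smooth affine algebraic supergroups, over an algebraically closed field of characteristic $p\ne2$. For $p>5$ the answer is Kac's list. For $p=5$ there are two more algebras. For $p=3$ the algebras $F(4)$ and $G(3)$ disappear and eleven others appear. We do not assume a Cartan matrix, an invariant form or a reductive even part.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p\neq2$; we allow $p=0$. Lie superalgebras $L=L_{\rm ev}\oplus L_{\rm od}$ are finite-dimensional and satisfy $[y,[y,y]]=0$ for odd $y$. Algebraic groups are affine and smooth.

### Previous results

Kac [K] classified the simple Lie superalgebras for $p=0$, using the Andreev–Vinberg–Elashvili list of modules with nonzero generic stabilizer. Guerreiro [Gu] began the modular version of that list, with the classification of modular simple Lie superalgebras as an intended application. Garibaldi and Guralnick [GG] completed the list. The application has remained open; see [Le] for conjectures.

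Elduque, Cunha–Elduque and Bouarroudj–Grozman–Leites found new simple Lie superalgebras for $p=3,5$ [E1, E2, CE, BGL]. The best classification result is that of [BGL]. It treats algebras with an indecomposable Cartan matrix, under some technical hypotheses.

Supergroups attached to Kac's list were constructed in [FG, Gav]. Bouarroudj and Zubkov [BZ] recently began the study of almost-simple supergroups in odd characteristic. Zubkov [Z] described the supergroups whose even part is $SL_2$, $PSL_2$ or $GL_2$.

### New results

Let $L$ be simple, and let $G$ be the identity component of its reduced automorphism group. Call $L$ **algebraic** if $\operatorname{ad}L_{\rm ev}\subset\operatorname{Lie}G$. This is automatic when $p=0$.

We write $\mathfrak{psl}(m|n)$ for $\mathfrak{sl}(m|n)$ modulo its centre. The periplectic and queer algebras are
$$\mathfrak{spe}(n)=\mathfrak{sl}_n\oplus(S^2k^n\oplus\Lambda^2k^{n*}),\qquad \mathfrak{psq}(n)=\mathfrak{pgl}_n\oplus\mathfrak{sl}_n .$$
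The odd bracket of $\mathfrak{psq}(n)$ is $uv+vu$ modulo scalars.

Let $\Lambda$ be the Grassmann algebra on $\xi_1,\dots,\xi_n$. The Cartan type algebras are:

- $W(n)=\operatorname{Der}\Lambda$;
- $S(n)$, the kernel of $\operatorname{div}(\sum a_i\partial_i)=\sum\partial_ia_i$;
- $\tilde S(n)=(1+\xi_1\cdots\xi_n)S(n)$, for $n$ even;
- $\tilde H(n)=\{\sum(\partial_if)\partial_i: f\in\Lambda\}$ and its derived algebra $H(n)$, given by $\deg f<n$.

**Theorem 1.1.** *A simple Lie superalgebra with nonzero odd part is algebraic if and only if it is isomorphic to one of the following.*

(a) *$\mathfrak{psl}(m|n)$ with $m\ge n\ge1$, $m\geq2$; $\mathfrak{osp}(m|2n)$ with $m,n\ge1$; $\mathfrak{spe}(n)$ or $\mathfrak{psq}(n)$ with $n\ge3$; $D(2,1;\alpha)$ with $\alpha\ne0,-1$.*

(b) *$F(4)$ or $G(3)$, if $p\ne3$.*

(c) *$W(n)$ with $n\ge2$; $S(n)$ with $n\ge3$; $\tilde S(n)$ with $n\ge4$ even; $H(n)$ with $n\ge4$.*

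(d) *One of the thirteen algebras in the table.*

| $p$ | name | type of $L_{\rm ev}$ | $L_{\rm od}$ | even, odd dimension |
|---|---|---|---|---|
| 5 | $\mathfrak{brj}(2;5)$ | $C_2$ | $L(\omega_1+\omega_2)$ | 10, 12 |
| 5 | $\mathfrak{el}(5;5)$ | $B_5$ | $L(\omega_5)$ | 55, 32 |
| 3 | $\mathfrak g(1,6)$ | $C_3$ | $L(\omega_3)$ | 21, 14 |
| 3 | $\mathfrak g(2,6)$ | $A_5$ | $L(\omega_3)$ | 34, 20 |
| 3 | $\mathfrak g(3,6)$ | $C_4$ | $L(\omega_3)$ | 36, 40 |
| 3 | $\mathfrak g(4,6)$ | $D_6$ | $L(\omega_6)$ | 66, 32 |
| 3 | $\mathfrak g(6,6)$ | $B_6$ | $L(\omega_6)$ | 78, 64 |
| 3 | $\mathfrak g(8,6)$ | $E_7$ | $L(\omega_7)$ | 133, 56 |
| 3 | $\mathfrak g(2,3)$ | $A_2A_1$ | $L(\omega_1+\omega_2)\otimes k^2$ | 10, 14 |
| 3 | $\mathfrak g(4,3)$ | $C_3A_1$ | $L(\omega_2)\otimes k^2$ | 24, 26 |
| 3 | $\mathfrak{el}(5;3)$ | $B_4A_1$ | $L(\omega_4)\otimes k^2$ | 39, 32 |
| 3 | $\mathfrak g(8,3)$ | $F_4A_1$ | $L(\omega_4)\otimes k^2$ | 55, 50 |
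| 3 | $\mathfrak g(3,3)$ | $B_3$ | $L(\omega_3)\oplus L(\omega_3)$ | 21, 16 |

Here $L(\lambda)$ is the irreducible module of highest weight $\lambda$, in Bourbaki's numbering. The even part is the image in $\mathfrak{gl}(L_{\rm od})$ of the Lie algebra of the simply connected group of the given type. Each name denotes the simple subquotient of the algebra so named in [BGL]. The existence and simplicity of these algebras are known [E1, E2, E3, CE, BGL]. What is new is that the list is complete.

**Corollary 1.2.** *The algebras in Theorem 1.1 are exactly the nonabelian composition factors, with nonzero odd part, of Lie superalgebras of smooth affine algebraic supergroups.*

**Corollary 1.3.** *Let $L$ be any simple Lie superalgebra such that $L_{\rm ev}$ is a quotient of the Lie algebra of a simply connected semisimple group and $L_{\rm od}$ is an irreducible $L_{\rm ev}$-module. Then $L$ appears in Theorem 1.1.*

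The theorem is the super analogue of Chevalley's classification, at the level of Lie superalgebras. It does not cover nonalgebraic simple superalgebras, so the full conjecture in [Le] remains open.

The proof does not use Kac's theorem, which it recovers for $p=0$. Nor does it use the classifications in [BGL] or [GG]. From [K] we take the division according to whether $L_{\rm od}$ is irreducible, the use of a filtration, and the study of brackets of extreme weight vectors. For the skew prolongations of §5 over $\mathbb C$, see also [Gal]. As in [Gu], the main modular tool is Premet's theorem on weights.

## 2. Reductive groups

Let $K\subset GL(V)$ be a connected reductive closed subgroup acting irreducibly. We use this notation:

- $K'$ is the derived group, and $\mathfrak k=\operatorname{Lie}K$;
- $\Phi$ is the root system, $\Phi_0=\Phi\cup\{0\}$, and $Q=\mathbb Z\Phi$;
- $\theta$ is the highest root, when $\Phi$ is irreducible;
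- $U^-$ is the negative maximal unipotent subgroup;
- $\Pi$ is the set of weights of $K'$ on $V$, and $\lambda$ is the highest weight;
- $x$ and $x^-$ are vectors of weights $\lambda$ and $w_0\lambda$.

The weight $\lambda$ is nonzero on each component of $\Phi$. When $p=0$, every dominant weight counts as restricted. We use the following standard facts; see [J].

**(F1)** If $Y$ is a quotient of a Weyl module, then $U^-x$ spans $Y$. Since $U^-$ fixes $x^-$, the tensor $x\otimes x^-$ generates $Y\otimes Y$.

**(F2)** (Curtis.) Irreducible modules with restricted highest weight remain irreducible and pairwise nonisomorphic under the root vectors. For a simply connected group they give all irreducible restricted modules of the Lie algebra.

**(F3)** $\operatorname{Ext}^1$ vanishes between irreducible Weyl modules, and $H^2(K,k)=0$ [J, II.4.11, II.4.13]. Since $p\ne2$, the following are irreducible Weyl modules: trivial and minuscule modules, $S^2A$ and $S^2A^*$ for $SL(A)$, and $\mathfrak{so}_7$ for $\mathrm{Spin}_7$.

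**(F4)** A $K$-stable subspace of $\mathfrak k$ contains, from each component of $\Phi$, no root spaces or all of them. The only exception is $G_2$ with $p=3$, where it may contain exactly the short root spaces. This follows from the Chevalley relations. In the exceptional case the short root subgroups generate a group of type $A_2$.

**Lemma 2.1.** *If $\lambda$ is restricted, then $\Pi$ is the same as in characteristic zero.*

*Proof.* This is Premet's theorem [P], except for a factor $G_2$ with $p=3$. There $L(a\omega_1+b\omega_2)=L(a\omega_1)\otimes L(b\omega_2)$, and $L(b\omega_2)$ is the twist of $L(b\omega_1)$ by the special isogeny [S, §11]. Short root vectors kill $L(b\omega_2)$, so $a\ge1$ because $\mathfrak k\subset\mathfrak{gl}(V)$.

Let $\Sigma$ consist of $0$ and the short roots, and $\Sigma'$ of $0$ and the long roots. The modules $L(\omega_1)$ and $L(2\omega_1)$ are Weyl modules, of dimensions $7$ and $27$. So $\Pi$ is the sum of $a$ copies of $\Sigma$ and $b$ copies of $\Sigma'$. Since $\Sigma+\Sigma'=\Sigma+\Phi_0$, we may replace each $\Sigma'$ by $\Phi_0$. This gives the characteristic zero set. ∎

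Let $S$ be the set of simple roots not orthogonal to $\lambda$. The **level** of $q\in Q$ is the sum of its coefficients at $S$. The **depth** of $\nu\in\Pi$ is the level of $\lambda-\nu$. For irreducible $\Phi$, let $m$ be the level of $\theta$ and $d$ the depth of $w_0\lambda$.

Roots of all levels $1,\dots,m$ exist, and $\lambda$ is the only weight of depth $0$. For restricted $\lambda$, Lemma 2.1 shows that root strings in $\Pi$ are unbroken. It also shows that one can descend within $\Pi$ from any weight to $w_0\lambda$ by subtracting simple roots. In particular all depths $0,\dots,d$ occur.

**Lemma 2.2.** *Let $Y$ be a quotient of the Weyl module of highest weight $\lambda$. Let $b:Y\times Y\to\operatorname{Lie}K'$ be nonzero, bilinear and $K'$-equivariant.*

1. *The map $b$ is determined by $h=b(x,x^-)$.*
2. *We have $w_0\lambda=-\lambda$, and $h$ lies in the Lie algebra of the maximal torus. As an additive function $\mathbb Z\lambda+Q\to k$, it vanishes on all roots orthogonal to $\lambda$.*
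3. *If $b$ is symmetric, $b(u,v)w+b(v,w)u+b(w,u)v=0$ identically, and $2\lambda\notin\Phi$, then $h(\lambda)=0$.*

*Proof.* Part 1 is (F1). The weight $\lambda+w_0\lambda$ of $h$ is fixed by $w_0$, so it is not a root, and hence is $0$. If $\alpha\perp\lambda$, the root subgroup $U_\alpha$ fixes $x$ and $x^-$. It therefore fixes $h$, so $h(\alpha)=0$. In part 3 we have $b(x,x)=0$, and the identity at $(x,x,x^-)$ gives $2hx=0$. ∎

Since $2\lambda\in Q$, the function $h$ is determined by its values on $S$. If $|S|=1$, then $h|_Q$ is a multiple of the level, and $b$ is unique up to a scalar.

For example, let $V$ be the spin module of $\mathrm{Spin}_7$. Then $b$ must be a multiple of the skew-symmetric map
$$\pi:\Lambda^2V=\mathfrak{so}(V)\longrightarrow\mathfrak{so}_7 \tag{2.1}$$
given by orthogonal projection. The kernel of $\pi$ consists of the Clifford multiplications by vectors of $k^7$. Its nonzero elements have rank $4$ or $8$.

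**Lemma 2.3.** *Suppose that $\Phi\ne\emptyset$ and $\lambda-w_0\lambda\in\Phi_0+\Phi_0$. Up to diagram automorphisms, $V$ is one of the following:*

1. *the natural module of $SL_n$ $(n\ge2)$, $Sp_{2n}$ $(n\ge2)$ or $SO_n$ $(n\ge5)$;*
2. *$A\otimes B$, where each factor is the natural module of a special linear or symplectic group;*
3. *$S^2A$ $(\dim A\ge3)$ or $\Lambda^2A$ $(\dim A\ge5)$, for $SL(A)$;*
4. *$L(\theta)$, with $\Phi$ irreducible;*
5. *a module in the following table.*

| $\Phi$ | $B_3$ | $B_4$ | $C_n,\ n\ge3$ | $D_5$ | $E_6$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|
| $\lambda$ | $\omega_3$ | $\omega_4$ | $\omega_2$ | $\omega_5$ | $\omega_1$ | $\omega_4$ | $\omega_1$ |
| $m$ | 2 | 2 | 2 | 1 | 1 | 2 | 3 |
| $d$ | 3 | 4 | 4 | 2 | 2 | 4 | 4 |

*Proof.* If $\Phi$ is reducible, it has two components, and on each $\lambda-w_0\lambda$ is a root. This root has positive even pairing with $\theta^\vee$, so it is $\theta$. This gives case 2.

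Let $\Phi$ be irreducible and write $\lambda-w_0\lambda=\alpha+\beta$. Pairing with $\theta^\vee$ shows that either $\alpha=\beta=\theta$ or $\langle\lambda,\theta^\vee\rangle=1$.

In the first case $\lambda=\theta$, or $V=S^2A$ in type $A$. In the second, $\lambda$ is any fundamental weight in types $A$ and $C$, a natural or spin weight in types $B$ and $D$, an exceptional entry of the table, or $\omega_7$ in type $E_7$.

The last is excluded because $d=3>2m$. In the classical types, the absolute values of the standard coordinates of $\lambda-w_0\lambda$ sum to at most $4$. This leaves the stated modules. ∎

Call $(\mathfrak a_0,V)$ a **Chevalley pair with group $K$** if $K$ is as above and contains the scalars, $\lambda$ is restricted, and $\mathfrak a_0$ is a $K$-stable subalgebra of $\mathfrak k$ containing all root vectors.

**Lemma 2.4.** *Let $\Gamma\subset GL(Y)$ be a connected closed subgroup acting irreducibly. Let $\mathfrak a_0\subset\operatorname{Lie}\Gamma$ be a $\Gamma$-stable subalgebra. Then $Y=V\otimes E$, where $\mathfrak a_0\subset\mathfrak{gl}(V)\otimes1$ and every element of $\Gamma$ has the form $g'\otimes g''$. The pair $(\mathfrak a_0,V)$ is a Chevalley pair whose group $K$ lies in the group $\Gamma_1$ of all $g'$ that occur.*

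*If $E=k$ and $\Gamma$ does not contain the scalars, then $\Gamma$ is semisimple, $K'\subset\Gamma$ and $\mathfrak a_0\subset\operatorname{Lie}K'$. In that case $K'$ is obtained from $\Gamma$ by at most replacing some factors $G_2$ by $A_2$.*

*Proof.* The $\mathfrak a_0$-socle of $Y$ is $\Gamma$-stable, and the connected group $\Gamma$ preserves its isotypic components. So $Y=V\otimes E$ with $V$ irreducible under $\mathfrak a_0$.

The group $\Gamma$ normalizes $\operatorname{End}(V)\otimes1$, which gives a homomorphism $\Gamma\to PGL(V)$. The preimage of its image in $GL(V)$ is $\Gamma_1$. Differentiating shows that $\mathfrak a_0\subset\operatorname{Lie}\Gamma_1$. Thus $\Gamma_1$ acts irreducibly and is reductive.

Let $K$ be generated by a maximal torus of $\Gamma_1$ and the root subgroups whose Lie algebras lie in $\mathfrak a_0$. By (F4), $K$ is reductive with exactly these roots, and $\mathfrak a_0\subset\mathfrak k$.

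Suppose $\lambda=\lambda_0+p\lambda_1$ with $\lambda_0$ restricted and $\lambda_1\neq0$ dominant. In Steinberg's tensor product decomposition, the product of $L(\lambda_0)$ with the highest weight line of $L(p\lambda_1)$ is then a proper $\mathfrak k$-submodule. This is impossible, so $\lambda$ is restricted.

The last assertions follow from (F4), because the centres of $\Gamma$ and $K$ consist of scalars and hence $K'$ and $\Gamma$ have the same rank. ∎

## 3. Reduction to three cases

Until §7, $L$ is simple and algebraic, with $L_{\rm od}\ne0$. By simplicity,
$$L_{\rm ev}=[L_{\rm od},L_{\rm od}],\qquad L_{\rm od}=[L_{\rm ev},L_{\rm od}],$$
and $L_{\rm ev}$ acts faithfully on $L_{\rm od}$. In particular $G$ embeds in $GL(L_{\rm od})$.

For $\dim V=n$, identify $W=W(n)$ with $\operatorname{Der}\Lambda(V^*)$. It is graded, with $W_{-1}=V$ and $W_i=\operatorname{Hom}(\Lambda^{i+1}V,V)$. Put $W^{(i)}=\bigoplus_{j\ge i}W_j$.

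Let $\mathfrak a=\bigoplus_{i\ge-1}\mathfrak a_i$ be a graded Lie superalgebra with $\mathfrak a_{-1}=V$ odd. It is **transitive** if no nonzero element of nonnegative degree centralizes $V$. It then embeds canonically in $W$. Call such an $\mathfrak a\subset W$ **admissible** if $(\mathfrak a_0,V)$ is a Chevalley pair, its group $K$ preserves $\mathfrak a$, and $\mathfrak a_1\ne0$.

The elements of $\mathfrak a_1$ lie in the skew prolongation
$$P=\{f\in\operatorname{Hom}(V,\mathfrak k): f(u)v=-f(v)u\text{ for all }u,v\}.$$

**Proposition 3.1.** *One of the following holds.*

**(A)** *$(L_{\rm ev},L_{\rm od})$ is a Chevalley pair, $K'$ acts on $L$ by automorphisms, and $L_{\rm ev}\subset\operatorname{Lie}K'$.*

**(B)** *$L$ is isomorphic to an admissible graded algebra.*

**(C)** *$L$ has a $G$-stable filtration with $L^{(0)}\supset L_{\rm ev}$ such that $\mathfrak a=\operatorname{gr}L$ is admissible. The image $\Gamma$ of $G$ in $GL(V)$ is semisimple, and the last two sentences of Lemma 2.4 apply.*

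*Proof.* Choose a maximal $G$-submodule $M\subset L_{\rm od}$. Put
$$L^{(-1)}=L,\qquad L^{(0)}=L_{\rm ev}\oplus M,\qquad L^{(i+1)}=\{y\in L^{(i)}:[y,L]\subset L^{(i)}\}\quad(i\geq0).$$
This is a $G$-stable Lie filtration. Its intersection is a proper ideal, hence zero. The algebra $\mathfrak a=\operatorname{gr}L$ is transitive, and $\mathfrak a_i$ has parity $i$. Apply Lemma 2.4 to the image $\Gamma$ of $G$ acting on $L_{\rm od}/M=V\otimes E$.

*Suppose $M\ne0$.* Then $\mathfrak a_1\ne0$ by transitivity. For $f\in\mathfrak a_1$ we have
$$f(u\otimes e)v\otimes e'=-f(v\otimes e')u\otimes e.$$
If $\dim E\geq2$, taking $e,e'$ independent gives $f=0$. So $E=k$, and $\mathfrak a$ is admissible.

If $\Gamma$ does not contain the scalars, we have (C). Otherwise some cocharacter of $G$ acts on $V$ by $t^j$ with $j\ne0$, and hence on $\mathfrak a_i$ by $t^{-ij}$. Its weight spaces split the filtration, which gives (B).

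*Suppose $M=0$ and $E=k$.* A scalar $t$ on $L_{\rm od}$ extends to an automorphism only if $t^2=1$. So Lemma 2.4 gives (A).

*Suppose $M=0$ and $\dim E\ge2$.* Apply the Jacobi identity to $u\otimes e$, $v\otimes e'$ and $w\otimes e''$, with $e''\notin\langle e,e'\rangle$. It gives $[u\otimes e,v\otimes e']=0$. Thus $\dim E=2$ and
$$[u\otimes e,v\otimes e']=\omega(e,e')\,b(u,v)$$
with $\omega$ alternating. So $L=(V\otimes e_1)\oplus L_{\rm ev}\oplus(V\otimes e_2)$ is a grading. It is transitive because $V$ is irreducible. The space $\{b(u,\cdot):u\in V\}$ is stable under $\Gamma_1\supset K$. This gives (B). ∎

## 4. Case (A)

Put $V=L_{\rm od}$ and $h=[x,x^-]$. By Lemma 2.2, $w_0\lambda=-\lambda$, and $L$ is determined up to isomorphism by $\Phi$, $\lambda$ and the line $kh$. So whenever only one line $kh$ is possible, $L$ is the algebra in Theorem 1.1 with the same $p,\Phi,\lambda$. Lemma 7.1, whose proof is independent, shows that the bracket of that algebra is equivariant.

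A root is twice a weight only if it is a long root of type $C_n$, $n\ge1$. Thus if $2\lambda\in\Phi$, then $V$ is the natural symplectic module and $L\cong\mathfrak{osp}(1|2n)$.

From now on assume $2\lambda\notin\Phi$, so that $h(\lambda)=0$. For $z\in V_\nu$, the Jacobi identity gives
$$h(\nu)z=-[[x^-,z],x]-[[x,z],x^-].$$
Therefore
$$\nu\in\Pi,\ h(\nu)\ne0\quad\Longrightarrow\quad\lambda-\nu\in\Phi\ \text{ or }\ \lambda+\nu\in\Phi. \tag{4.1}$$

Moreover, *$h$ is nonzero on every component of $\Phi$.* Otherwise a simple factor of $K'$ would fix $h$. It would then act trivially on the module generated by $h$. By (F1) that module is $L_{\rm ev}$, which contains all root vectors.

### 4.1. Irreducible $\Phi$

**Step 1.** Suppose some root $\gamma$ has $h(\gamma)\ne0$ and $\langle\lambda,\gamma^\vee\rangle\ge2$.

Apply (4.1) to $\lambda-2\gamma$. It gives $2(\lambda-\gamma)\in\Phi$. Hence $\Phi=C_n$ and $\lambda=\gamma\pm\varepsilon_j$ for some $j$. Put $h_i=h(\varepsilon_i)$, which is zero when $\varepsilon_i\perp\lambda$. There are three possibilities.

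- $\lambda=3\varepsilon_1$. Then $h(\lambda)=0$ forces $p=3$, and $\lambda$ is not restricted.
- $\lambda=2\varepsilon_1+\varepsilon_2$. Then $h_2=-2h_1\ne0$. If $n\ge3$, the weight $2\varepsilon_2+\varepsilon_3$ violates (4.1). If $n=2$, the weight $\varepsilon_1-2\varepsilon_2$ gives $5h_1=0$. So $p=5$ and $L\cong\mathfrak{brj}(2;5)$.
- $\lambda=\varepsilon_1+\varepsilon_2+\varepsilon_3$. Then $h_1=h_2=h_3\ne0$, so $p=3$. If $n\ge5$, the weight $\varepsilon_1+\varepsilon_4+\varepsilon_5$ violates (4.1). So $L\cong\mathfrak g(1,6)$ or $\mathfrak g(3,6)$.

We may now assume that
$$h(\gamma)=0\quad\text{for every root }\gamma\text{ with }\langle\lambda,\gamma^\vee\rangle\ge2. \tag{4.2}$$

**Step 2.** Suppose $S=\{\alpha_i\}$.

By (4.2), $\lambda=\omega_i$. On $Q$, the function $h$ is a nonzero multiple of the level, so $h(2\lambda)=0$ gives $p\mid d$. By (4.1), every integer strictly between $m$ and $d-m$ is divisible by $p$. Hence $d\le2m+2$.

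By (4.2), a root $\gamma$ of level $j\in\{1,2\}$ has $\langle\lambda,\gamma^\vee\rangle=1$. This means $|\gamma|^2=j|\alpha_i|^2$.

If $m=1$, then $p=d=3$. Every dominant root has level $1$, so $\Phi$ is simply laced and $\lambda$ is minuscule. The self-dual minuscule weights with $d=3$ are $(A_5,\omega_3)$, the half-spin weights of $D_6$, and $(E_7,\omega_7)$. These give $\mathfrak g(2,6)$, $\mathfrak g(4,6)$ and $\mathfrak g(8,6)$.

If $m\ge2$, then $\Phi$ has type $B$, $C$ or $F_4$, the root $\alpha_i$ is short, and all roots of level $2$ are long. In $F_4$, the short roots $0121$ and $1232$ exclude $i=3$ and $i=4$. In $C_n$, the root $\varepsilon_1+\varepsilon_2$ excludes $i\ge2$, and $i=1$ has $2\lambda\in\Phi$.

So $V$ is the spin module of $B_n$, with $d=n\le6$ and $p\mid n$. The case $n=3$ is impossible, because the map (2.1) is skew-symmetric. The cases $n=5,6$ give $\mathfrak{el}(5;5)$ and $\mathfrak g(6,6)$.

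**Step 3.** Suppose $|S|\ge2$.

The sum of the simple roots in a connected subdiagram $D$ is a root. So (4.2) gives
$$\sum_{\alpha\in D\cap S}h(\alpha)=0\quad\text{whenever }|D\cap S|\ge2.$$
Start from $\alpha\in S$ with $h(\alpha)\ne0$, and enlarge $D$ one node at a time. The next element $\alpha'$ of $S$ that we meet has $h(\alpha')=-h(\alpha)$.

A third element $\alpha''$ would have $h(\alpha'')=0$. But the path from $\alpha''$ to the nearer of $\alpha,\alpha'$ contains exactly two elements of $S$, and so gives $h(\alpha'')\ne0$. Thus $S=\{\alpha,\alpha'\}$. By (4.2), $\lambda$ is the sum of the two corresponding fundamental weights.

Call the pair of coefficients at $\alpha,\alpha'$ the bilevel. By (4.2), no root has bilevel $(2,1)$ or $(1,2)$. Ascending from the sum of all simple roots to $\theta$, we see that $\theta$ has bilevel $(1,1)$. So $\Phi$ is simply laced. Normalize roots to have square length $2$. Then $(\lambda,\theta)=2$, and Cauchy–Schwarz gives $d=2(\lambda,\lambda)\ge4$.

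Descending from $\lambda-\theta$ to $-\lambda$, we meet a weight $\nu$ such that $\lambda-\nu$ has bilevel $(2,1)$ or $(1,2)$. By (4.1), $\lambda+\nu$ is a positive root. Since $h(\lambda+\nu)\ne0$, its level is $1$. Hence $d=4$, and equality in Cauchy–Schwarz gives $\lambda=\theta$. Since $|S|=2$, we have $\Phi=A_{n-1}$ with $n\ge3$.

The line $kh$ is determined. By Lemma 2.2, the bracket pulled back to the Weyl module $\mathfrak{sl}_n$ is that of $\mathfrak{psq}(n)$, up to a scalar. If $p\mid n$, this bracket does not kill the identity matrix, so it does not descend to $V=\mathfrak{psl}_n$. Thus $p\nmid n$ and $L\cong\mathfrak{psq}(n)$.

### 4.2. Reducible $\Phi$

Split $\Phi=\Phi_1\sqcup\Phi_2$ into nonempty unions of components. Correspondingly $V=V_1\otimes V_2$, $\lambda=\lambda_1+\lambda_2$ and $\Pi=\Pi_1+\Pi_2$. Since $2\Pi_i\subset Q$, the function $h$ extends to $\Pi_i$.

Put $\Pi_i^\circ=\Pi_i\setminus\{\pm\lambda_i\}$. This set is empty exactly when $\Phi_i=A_1$ and $V_i=k^2$. For every splitting we have the following.

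**(i)** *If $\Pi_1^\circ$ and $\Pi_2^\circ$ are both nonempty, then $h$ vanishes on both.* Indeed (4.1) gives $h(\nu_1\pm\nu_2)=0$ for $\nu_i\in\Pi_i^\circ$.

**(ii)** *$h(\lambda_1)=-h(\lambda_2)\ne0$.* If $\Pi_i^\circ$ is empty, then $2\lambda_i$ is the only positive root of $\Phi_i$, and $h$ is nonzero on it. If neither set is empty and $h(\lambda_1)=0$, then (i) shows that $h$ vanishes on $\Pi_1$. It then vanishes on $\Phi_1$, a contradiction.

**(iii)** *If $\nu\in\Pi_1^\circ$ and $h(\lambda_1-\nu)\ne0$, then $\lambda_1-\nu\in\Phi$.* Apply (4.1) to $\nu+\lambda_2$.

Now let $\Phi_1$ be irreducible, and compute levels and depths for $V_1$. We claim that $2\lambda_1\in\Phi_0+\Phi_0$.

Suppose not. For any root $\gamma$ with $(\lambda_1,\gamma)>0$, apply (iii) to $\nu=\gamma-\lambda_1$. It gives $h(\gamma)=c$, where $c=2h(\lambda_1)\ne0$. So on $\mathbb Z\Phi_1$, the function $h$ is $c$ times the level. From $h(2\lambda_1)=c$ we get $d\ne2$.

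Also $d\ne1$: for a simple root $\alpha$ of level $1$, the weight $\alpha-\lambda_1$ has depth $d-1$ and differs from $\lambda_1$. So $\Pi_1^\circ$ contains a weight of depth $2$. By (iii) there is a root $\gamma$ of level $2$. Then $h(\gamma)$ equals both $c$ and $2c$, a contradiction.

Thus $V_1$ is a self-dual module from Lemma 2.3. Call it **natural** if it is the natural module of $Sp_{2n}$ $(n\geq1)$ or $SO_n$ $(n\geq3)$. The other possibilities are as follows.

- *$\lambda_1=\theta$ in rank at least $2$.* A root $\nu\perp\theta$ would violate (iii), so $\Phi_1=A_2$. Taking $\nu=-\alpha_1,-\alpha_2$ gives $h(2\alpha_1+\alpha_2)=h(\alpha_1+2\alpha_2)=0$. Hence $p=3$ and $h(\alpha_1)=h(\alpha_2)$.
- *The table entries $B_4$, $C_n$, $F_4$.* A weight of depth $3$ and (iii) force $p=3$. For $C_n$ with $n\ge4$, the weight $\varepsilon_3+\varepsilon_4$ has depth $2$ and violates (iii). So $n=3$.
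- *The entry $B_3$.* Here $d=3$, so (ii) gives $p\ne3$.
- *The entry $G_2$.* If $p=3$, then $h$ kills the long roots. Its $G_2$-component then lies in the ideal generated by the short root vectors, so $L_{\rm ev}$ contains no long root vector. Hence $p\neq3$.

In each surviving case, $h$ is a nonzero multiple of the level on $\mathbb Z\Phi_1$, and $d\ge3$. So $h$ takes different values on weights of depths $1$ and $2$, and these lie in $\Pi_1^\circ$. By (i), $V_2=k^2$. By (ii), the line $kh$ is determined. We obtain, in order,
$$\mathfrak g(2,3),\quad \mathfrak{el}(5;3),\quad \mathfrak g(4,3),\quad \mathfrak g(8,3),\quad F(4),\quad G(3).$$

It remains to treat the case where all $r$ tensor factors of $V$ are natural.

Suppose that $\Phi_1=\Phi'\sqcup\Phi''$ is reducible and $\Pi_2^\circ\ne\emptyset$. By (i)–(iii), $\lambda_1-\nu\in\Phi$ for all $\nu\in\Pi_1^\circ$. A weight $\nu=-\lambda'+\nu''$ with $\nu''\in\Pi''^\circ$ would violate this. By symmetry, $V_1=k^2\otimes k^2$, the natural module of $SO_4$. Moreover (i) gives $h(\lambda')=h(\lambda'')$.

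If $r\ge4$, apply this to any two components and to their complement. We find that $r=4$ and that $h$ takes the same nonzero value on all four highest weights. This contradicts $h(\lambda)=0$.

If $V=k^2\otimes k^2\otimes k^2$, the values of $h$ on the three highest weights are nonzero and sum to zero. These are the data of $D(2,1;\alpha)$.

In all remaining cases $V=V_1\otimes V_2$ with both factors natural, and $h$ vanishes on each $\Pi_i^\circ$. For $SO_4$ this is (i), and otherwise it follows from Lemma 2.2(2). Let the invariant form on $V_i$ have symmetry sign $\epsilon_i$, and put
$$\sigma_i(u,u')w=(u',w)u-\epsilon_i(u,w)u'.$$
By Lemma 2.2(1), the bracket is
$$[u\otimes v,u'\otimes v']=c_1(v,v')\,\sigma_1(u,u')+c_2(u,u')\,\sigma_2(v,v').$$
It is symmetric only if $\epsilon_1\epsilon_2=-1$, and $h(\lambda)=0$ fixes the ratio $c_1:c_2$. So $L$ is orthosymplectic. This completes case (A).

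## 5. Admissible graded algebras

**Proposition 5.1.** *Let $\mathfrak a$ be admissible and $n=\dim V$. One of the following holds.*

**(I)** *$K=GL(V)$. Either $\mathfrak a=W(n)$, or $n\ge3$ and $S(n)\subset\mathfrak a\subset S(n)+\mathfrak{gl}(V)$.*

**(II)** *$K'=SO(V)$, $n\ge4$, and $H(n)\subset\mathfrak a\subset\tilde H(n)+\mathfrak{co}(V)$.*

**(III)** *$\mathfrak a_2=0$, and the ideal $V\oplus[V,\mathfrak a_1]\oplus\mathfrak a_1$ is one of the following, with its standard grading:*

- *$\mathfrak{psl}(A|B)$, with $V=A\otimes B$, $\mathfrak a_1=V^*$, $\dim A\ge3$ and $\dim B\geq1$;*
- *$\mathfrak{spe}(A)$, with $(V,\mathfrak a_1)=(S^2A,\Lambda^2A^*)$ and $\dim A\ge3$, or $(\Lambda^2A,S^2A^*)$ and $\dim A\ge4$;*
- *$\mathfrak{osp}(2|n)$, with $K'=Sp(V)$ and $n\ge4$.*

**(IV)** *$\lambda$ is a root, $\mathfrak a_2=0$, and $\mathfrak a_1=kf$ for a $K'$-equivariant embedding $f:V\to\mathfrak a_0$.*

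**(V)** *$p=3$, $V$ is the spin module of $\mathrm{Spin}_7$, $\mathfrak a_1=\{\pi(w,\cdot):w\in V\}$, $\dim\mathfrak a_2\le1$ and $\mathfrak a_3=0$.*

*Proof.* The tensors killed by all the maps $u\otimes v\mapsto f(u)v$, for $f\in P$, form a proper submodule of $V\otimes V$. By (F1), some $f\in P$ satisfies
$$0\ne f(x)x^-=-f(x^-)x\in\mathfrak kx\cap\mathfrak kx^-.$$
A weight of this intersection has the form $\lambda-\alpha=w_0\lambda+\beta$ with $\alpha,\beta\in\Phi_0$. So Lemma 2.3 applies, and we go through its cases.

We will use the following elementary fact.

> **(L)** If $\dim A\ge2$ and a bilinear map $\mu:A\times A\to A$ satisfies $\mu(a,a')\in\langle a,a'\rangle$ for all $a,a'$, then $\mu(a,a')=\ell(a)a'+\ell'(a')a$ for unique $\ell,\ell'\in A^*$.

For the symmetric part of $\mu$, apply unique factorization to the identity $\mu(a,a)\wedge a=0$. For the skew part, write $\mu(e_i,e_j)=c_{ij}e_j-c_{ji}e_i$. Evaluating at $(e_i,e_j+e_l)$ shows that $c_{ij}$ does not depend on $j$.

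**Tensor products.** Let $V=A\otimes B$ with $\dim A\ge3$ and $\dim B\ge2$. The case $k^2\otimes k^2$ is orthogonal and is treated below.

For $f\in P$, write $f(a\otimes b)=X(a,b)\otimes1+1\otimes Y(a,b)$ with $X,Y$ bilinear. Skew-symmetry, with $b,b'$ independent, gives $X(a,b)a'\in\langle a,a'\rangle$. By (L), after moving a scalar from $X$ to $Y$, we have $X(a,b)a'=\psi(a',b)a$ for a bilinear form $\psi$. Skew-symmetry with $a,a'$ independent now determines $Y$:
$$f(a\otimes b)(a'\otimes b')=\psi(a',b)\,a\otimes b'-\psi(a,b')\,a'\otimes b. \tag{5.1}$$
These maps form the degree one part of $\mathfrak{pgl}(A|B)$, which is irreducible.

If $A$ is symplectic of dimension at least $4$ and $\psi\ne0$, then $a'\mapsto\psi(a',b)a$ is not in $\mathfrak{csp}(A)$ for general $a,b$. The same holds for $B$. So both factors are special linear.

**Symmetric squares.** Let $V=S^2A$, so that $\mathfrak k=\mathfrak{gl}(A)$. Skew-symmetry reads
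$$(f(a^2)b)\,b=-(f(b^2)a)\,a$$
in the symmetric algebra of $A$. Hence $f(a^2)b\in ka$. By (L), $f(a^2)b=\psi(a,b)a$ with $\psi$ bilinear, and the displayed identity makes $\psi$ alternating. So $P=\Lambda^2A^*$, the degree one part of $\mathfrak{spe}(A)$.

**Exterior squares.** Let $V=\Lambda^2A$ with $\dim A\ge5$. For independent $a,b$, put $X=f(a\wedge b)$. Skew-symmetry gives $X\cdot\Lambda^2A\subset\langle a,b\rangle\wedge A$.

Applying this to $c\wedge c'$ with $c\in\langle a,b\rangle$ shows that $X$ preserves $\langle a,b\rangle$. The induced map on $A/\langle a,b\rangle$ acts by zero on the exterior square. As this quotient has dimension at least $3$, the induced map is zero. By (L),
$$f(a\wedge b)c=\psi(a,c)b-\psi(b,c)a. \tag{5.2}$$
Skew-symmetry of $f$ is equivalent to symmetry of $\psi$. So $P=S^2A^*$, again the degree one part of $\mathfrak{spe}(A)$.

**Symplectic modules.** Let $K'=Sp(V)$ with $n\geq4$. If $f\in P$ takes values in $\mathfrak{sp}(V)$, then $(f(u)v,w)$ is skew in $u,v$ and symmetric in $v,w$, hence zero. So $f$ is determined by its scalar part, and $\dim P\le n$. Thus $P$ is the degree one part of $\mathfrak{osp}(2|n)$.

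**Orthogonal modules.** Let $K'=SO(V)$ with $n\ge4$. The equation $(f(u)u,u)=0$ shows that the scalar part of $f$ vanishes. Hence $P=\Lambda^3V$ and $\mathfrak a\subset\tilde H(n)+\mathfrak{co}(V)$.

If $n\ne6$, then $\Lambda^3V$ is irreducible. Indeed, monomials in an orthonormal basis have distinct characters under even sign changes, and their lines are permuted transitively.

If $n=6$, then $V=\Lambda^2A$ with $\dim A=4$, and $P=S^2A^*\oplus S^2A$. If $\mathfrak a_1$ is one summand, it is given by (5.2), after replacing $A$ by $A^*$ if necessary.

Otherwise $\mathfrak a_1=\Lambda^3V$, and we have (II). Indeed, for $3\le s<n$ and $j>s$, the Poisson bracket of $\xi_1\xi_2\xi_j$ with $\xi_j\xi_3\cdots\xi_s$ is $\pm\xi_1\cdots\xi_s$. Induction on $s$ gives $H(n)\subset\mathfrak a$.

**The group $GL(V)$.** If $n=2$, then $W_1$ is irreducible and $\mathfrak a=W(2)$. Let $n\ge3$. If $f(u)v\in\langle u,v\rangle$ for all $f\in\mathfrak a_1$ and all $u,v$, then (L) shows that $\mathfrak a_1$ is given by (5.1) with $\dim B=1$.

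Otherwise, in some basis, an element of $\mathfrak a_1$ has a nonzero coefficient at $\xi_1\xi_2\partial_3$. By $K$-stability, $\mathfrak a_1$ contains all $\xi_i\xi_j\partial_l$ with $i,j,l$ distinct.

Put $D_{jl}=\xi_j\partial_j-\xi_l\partial_l$. The algebra $S(n)$ is spanned by the $\xi^J\partial_l$ with $l\notin J$ and the $\xi^JD_{jl}$ with $j,l\notin J$. For distinct $i,j,l$ we have
$$[\xi_j\partial_l,\ \xi^J\xi_l\partial_j]=\pm\xi^JD_{jl}\qquad(j,l\notin J),$$
$$[\xi_iD_{jl},\ \xi^J\partial_l]=2\xi_i\xi^J\partial_l\qquad(j\in J,\ i,l\notin J).$$
By induction, $S(n)\subset\mathfrak a$.

Now $\operatorname{div}\mathfrak a$ is an $S(n)$-submodule of $\operatorname{div}W=\Lambda^{<n}$. If it contains a nonconstant element, it contains the $\xi_l$, and then all of $\Lambda^{<n}$. This gives (I).

**Vanishing of $\mathfrak a_2$ in (III).** Regard $F\in\mathfrak a_2$ as an alternating map $V\times V\to\mathfrak a_0$. Suppose $\mathfrak a_2\ne0$. Since $Kx$ spans $V$, some $F$ has $f=F(x,\cdot)\ne0$. Then
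$$f(x)=0,\qquad f(V)\subset\{f'(x):f'\in\mathfrak a_1\}.$$

In $\mathfrak{osp}(2|n)$, if $f$ corresponds to $w\in V$, then the component of $f(x)$ in $\mathfrak{sp}(V)=S^2V$ is $wx\ne0$. This is a contradiction.

In the other cases, a vector $y\in Kx$ has the form $a\otimes b$, $a^2$ or $a\wedge a'$. Let $A_y\subset A$ be $ka$, $ka$ or $\langle a,a'\rangle$ respectively. By our formulas, each $f'(y)$ acts on $A$ with image in $A_y$. In the tensor case this holds modulo scalars.

For general $y$, the map given by $f(y)$ is nonzero and $A_y\cap A_x=0$. So it cannot agree with any $f'(x)$. In the tensor case they cannot differ by a nonzero scalar either, because their difference has rank at most $2<\dim A$. Hence $\mathfrak a_2=0$.

**The remaining modules.** Let $f\in P$ be a nonzero $U^-$-fixed weight vector. By (F1), it is determined by $z=f(x)\ne0$. Let $\beta\in\Phi_0$ be the weight of $z$. Then $f$ has weight $\beta-\lambda$, and $zV=f(V)x\subset\mathfrak kx$. Thus
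$$\lambda-\beta\text{ is dominant},\qquad zx=0,\qquad\text{the weights of }zV\text{ lie in }\lambda-\Phi_0. \tag{5.3}$$

*The case $\lambda=\theta$.* We show that $\beta=\theta$. No root $\nu$ with $(\nu,\theta)\le0$ lies in $\theta-\Phi_0$.

- If $\beta=0$, then $z$ acts on $V_\nu$ by an affine function of $\nu$. This function vanishes at $\pm\theta$ and at all roots with $(\nu,\theta)\le0$. So $z=0$, a contradiction.
- If $\beta$ is a root with $(\beta,\theta)\le0$, then $V_\beta\subset zV$ contradicts (5.3).
- If $\langle\beta,\theta^\vee\rangle=1$, then $\langle\theta,\beta^\vee\rangle\ne0$ in $k$. Here we use that $\lambda=\theta$ does not occur for $G_2$ when $p=3$, by the proof of Lemma 2.1. So $zx^-\ne0$, and its weight $\beta-\theta$ contradicts (5.3).

*The table of Lemma 2.3.* Here $|\langle\nu,\gamma^\vee\rangle|\le2$ for all weights $\nu$ and roots $\gamma$. So if $\beta$ is a root, then $V_\nu\subset zV$ whenever $(\nu,\beta)>0$, and $zx=0$ implies $(\lambda,\beta)\ge0$.

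Suppose $\beta$ is a root orthogonal to $\lambda$. The reflection $s_\beta$ preserves depths, so (5.3) shows that every weight not orthogonal to $\beta$ has depth at most $m$. This is impossible in each case:

- For $B_4$, $C_n$ and $F_4$, the roots of level $1$ span $Q$. So some such root $\gamma$ is not orthogonal to $\beta$, and $\gamma-\lambda$ has depth $3>m$.
- For $D_5$ and $E_6$, the weights of depth $2$ are those of a natural module of the Levi subgroup $A_4$ or $D_5$. Some of them are not orthogonal to $\beta$.
- For $B_3$ and $G_2$, the weight $\lambda-\beta$ is not dominant.

Suppose $(\lambda,\beta)>0$. Then $\lambda-\beta$ is a dominant weight of $V$ other than $\lambda$, so it is $0$. Thus $f$ is an equivariant embedding $V\to\mathfrak k$ whose image contains exactly the short root spaces. By (F4), $\Phi=G_2$ and $p=3$.

Suppose $\beta=0$. Root subgroups orthogonal to $\lambda$ fix $f$ and $x$, and hence $z$. So $z$ acts on weights of depth $j$ by $cj$, with $c\ne0$. Since $d>m$, (5.3) gives $p\mid d$. Thus $\Phi=B_3$ and $p=3$.

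In each surviving case, including $\lambda=\theta$, the vector $f$ is unique up to a scalar. Every vector of minimal weight in $P$ is $U^-$-fixed. So $P$ has a unique minimal weight, of multiplicity one.

If that weight is $0$, then $P=kf$. Since $f(x)\ne0$, the argument used for (III) gives $\mathfrak a_2=0$. This is (IV).

For $B_3$ the minimal weight is minuscule, so $P\cong V$. By the orthogonal case, the elements of $P$ take values in $\mathfrak k\cap\mathfrak{so}(V)=\mathfrak{so}_7$. By (2.1), $P=\{\pi(w,\cdot)\}$.

An element of $\mathfrak a_2$ therefore has the form $\pi(Tu,v)$ with $T\in\operatorname{End}V$ and $\pi(Tu,u)=0$. Since $\ker\pi$ has no element of rank $2$, the map $T$ is scalar. So $\mathfrak a_2\subset k\pi$. An element of $\mathfrak a_3$ has the form $\phi(u)\pi(v,w)$ and vanishes when $u=v$, so $\phi=0$. This is (V). ∎

## 6. Cases (B) and (C)

We postpone type (V) to §6.2.

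In case (B), the algebra $\mathfrak a$ is simple. Types (I), (II) and (III) give $W(n)$, $S(n)$, $H(n)$ and the algebras listed in (III). Type (IV) is impossible, because $V\oplus f(V)$ is a proper ideal.

### 6.1. Case (C), types (III) and (IV)

The symplectic case of (III) does not occur, because there $[V,\mathfrak a_1]\not\subset\mathfrak{sp}(V)$. In the other cases $L_{\rm ev}=\mathfrak a_0$ and $M=\mathfrak a_1$, and $\operatorname{Hom}_{\mathfrak a_0}(V,M)=0$ by (F2).

Let $N$ be the scheme-theoretic kernel of $G\to\Gamma$. A point $g$ of $N$, over any $k$-algebra, acts trivially on $\operatorname{gr}L$, and hence on $L_{\rm ev}$ and $M$. So $g-1$ is given by an $\mathfrak a_0$-homomorphism $V\to M$, which must vanish. Thus $G\cong\Gamma$. Hence $K'$ acts on $L$, with $L_{\rm ev}\subset\operatorname{Lie}K'$.

In type (III), (F3) gives $L_{\rm od}=V\oplus M$. We have $[M,M]\subset L^{(2)}=0$. Also $[V,V]=0$ by Lemma 2.2. Indeed, either $V$ is not self-dual, or $V=\Lambda^2k^4$, where $d=2$ and $h(\lambda)=0$ force $h=0$. So $L\cong\operatorname{gr}L$, and we are in case (B).

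In type (IV), $M$ is the trivial module. Since $L_{\rm od}=[L_{\rm ev},L_{\rm od}]$, the extension of $V$ by $M$ does not split. So $L_{\rm od}$ is a quotient of the Weyl module of highest weight $\lambda$. Lemma 2.2 gives $h\ne0$ with $h(\lambda)=0$.

The dominant root $\lambda$ has level $1$ or $2$, so this is impossible when $|S|=1$. Hence $\Phi=A_{n-1}$ with $n\ge3$, and the line $kh$ is determined. The module $L_{\rm od}$ is a reducible quotient of $\mathfrak{sl}_n$. So $p\mid n$, $L_{\rm od}=\mathfrak{sl}_n$, and $L\cong\mathfrak{psq}(n)$.

### 6.2. Type (V)

We first show that $\mathrm{Spin}_7$ acts on $L$, inducing its given action on $\operatorname{gr}L$. This is clear in case (B).

In case (C), $\Gamma=\mathrm{Spin}_7$, and $L_{\rm ev}$ is a central extension of $\mathfrak{so}_7$ by $\mathfrak a_2$. A point of the kernel $N$ acts trivially on $\mathfrak a_2$ and on $[L_{\rm ev},L_{\rm ev}]$, and hence on $L_{\rm ev}$. As above, $N$ embeds $G$-equivariantly in $\operatorname{Hom}_{\mathfrak a_0}(V,M)\cong\mathbb G_a$. The group $G$ acts on this line through $\Gamma$, hence trivially. So $N$ is central and unipotent.

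The unipotent radical of $G$ lies in $N$. By (F3) it has a reductive complement. This complement meets $N$ trivially, so it maps isomorphically onto $\mathrm{Spin}_7$.

In both cases, (F3) now gives $L_{\rm od}=V\otimes E$ with $\dim E=2$. It also shows that $L_{\rm ev}$ is the sum of one copy of $\mathfrak{so}_7$ and a trivial module. By the uniqueness of (2.1), these summands are $\mathfrak{so}_7\otimes t$, for some $t\in\operatorname{End}E$, and a subspace of $1\otimes\operatorname{End}E$. Therefore
$$[u\otimes e,v\otimes e']=\omega(e,e')\,\pi(u,v)\otimes t+(u,v)\,1\otimes b(e,e'),$$
with $\omega$ alternating.

The expression $\pi(u,v)w$ is alternating in all three variables, and $\dim E=2$. So the first term contributes zero to the Jacobi identity. Taking $u,v,w$ independent with $(u,v)\ne0$ then gives $b=0$.

Hence $L_{\rm ev}=\mathfrak{so}_7\otimes t$. Closure under the bracket gives $t^2\in kt$. The equality $L_{\rm od}=[L_{\rm ev},L_{\rm od}]$ makes $t$ invertible. So $t$ is scalar and $L$ is unique. By Lemma 7.1 the same computation applies to $\mathfrak g(3,3)$, so $L\cong\mathfrak g(3,3)$.

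### 6.3. Case (C), types (I) and (II)

Here $\mathfrak a_0$ is $\mathfrak{sl}(V)$ or $\mathfrak{so}(V)$. So either $\operatorname{gr}L=S(n)$, or $H(n)\subset\operatorname{gr}L\subset\tilde H(n)$. Let $\mathfrak d$ be $S(n)$ or $\tilde H(n)$ respectively.

**Embedding in $W$.** We use the Guillemin–Sternberg–Blattner construction. The algebra $L$ acts by derivations on the supercommutative algebra $\operatorname{Hom}_{U(L^{(0)})}(U(L),k)$, which has dimension $2^n$ by PBW.

Take odd elements $y_i$ forming a basis of $L/L^{(0)}$, and odd elements $\xi_j$ of this algebra with $(y_i\xi_j)(1)=\delta_{ij}$. Applying products of the $y_i$ shows that the monomials in the $\xi_j$ are independent. So this algebra is $\Lambda$. We obtain an embedding $L\subset W$ with $L^{(i)}=L\cap W^{(i)}$, and we may assume that $\operatorname{gr}L\subset\mathfrak d$.

**The Koszul complex.** Let $t_1,\dots,t_n$ be commuting variables, and let $\delta=\sum t_j\partial_j$ act on $\Lambda[t_1,\dots,t_n]$. This Koszul complex is exact except at the constants, in every characteristic. In particular,
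$$\partial_ig_j+\partial_jg_i=0\text{ for all }i,j\quad\Longrightarrow\quad g_j=\partial_jg\text{ for some }g. \tag{6.1}$$

Identify $\sum a_i\partial_i$ with $\sum a_it_i$. Let $D=\operatorname{div}$ if $\mathfrak d=S(n)$, and $D=\delta$ if $\mathfrak d=\tilde H(n)$. In both cases
$$\mathfrak d=\ker (D|_W),\qquad D[\partial_j,X]=-\partial_jDX.$$
It follows that no nonzero element of positive degree in $W/\mathfrak d$ is killed by $V$.

**Normal form.** For even $s\ge2$, call $L$ *$s$-close* if $L^{(i)}\subset\mathfrak d+W^{(i+s)}$ for all $i\ge-1$. By parity, $L$ is $2$-close.

Suppose that $L$ is $s$-close, and assume $s<n$ if $\mathfrak d=S(n)$. We show that a conjugate of $L$ is $(s+2)$-close.

Taking the component of degree $i+s$ defines linear maps $c:\operatorname{gr}_iL\to(W/\mathfrak d)_{i+s}$. They satisfy
$$c([y,y'])=[c(y),y']+[y,c(y')].$$
The elements $\eta_j=Dc(\partial_j)$ therefore satisfy $\partial_i\eta_j+\partial_j\eta_i=0$. By (6.1), $\eta_j=\partial_j\eta$ with $\eta$ of degree $s$ in the $\xi_i$.

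We claim that $\eta=Dw$ for some $w\in W_s$. For $D=\operatorname{div}$ this holds because $s<n$. For $D=\delta$ we have $\partial_j\delta\eta=-\delta\eta_j=0$. Since $\delta\eta$ has positive degree in the $\xi_i$, it vanishes, and Koszul exactness gives $w$.

Conjugate $L$ by the automorphism $\xi_i\mapsto\xi_i-w(\xi_i)$ of $\Lambda$. This replaces $c(y)$ by $c(y)+[y,w]$, which vanishes on $V$.

Now let $y\in\operatorname{gr}_iL$ with $i\ge0$, and suppose $c$ vanishes in lower degrees. Then $[v,c(y)]=c([v,y])=0$ for all $v\in V$, so $c(y)=0$. Thus $c=0$, and by parity $L$ is $(s+2)$-close.

**Conclusion.** If $\mathfrak d=\tilde H(n)$, iteration gives $L\subset\tilde H(n)$. Since $L$ is perfect, $L\subset H(n)$. Comparing dimensions gives $L=H(n)$.

If $\mathfrak d=S(n)$ and $n$ is odd, iteration gives $L=S(n)$. If $n$ is even, we reach $s=n$. Since $W^{(n)}=0$, we then have $L^{(0)}=S(n)\cap W^{(0)}$ and
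$$L=L^{(0)}\oplus\{v+c(v):v\in V\}.$$
Here $c:V\to W_{n-1}=\xi_1\cdots\xi_nV$ is $\mathfrak{sl}(V)$-equivariant. By Schur's lemma, $c(v)=\kappa\,\xi_1\cdots\xi_nv$ for some $\kappa\in k$. If $\kappa=0$, then $L=S(n)$. Otherwise rescaling $\xi_1$ gives $L\cong\tilde S(n)$.

This proves that every algebraic simple Lie superalgebra with nonzero odd part appears in Theorem 1.1.

## 7. The converse and the corollaries

**Lemma 7.1.** *Let $\tilde K$ be simply connected and semisimple, and let $V$ be an irreducible $\tilde K$-module with restricted highest weight. Let $L$ be a Lie superalgebra such that $L_{\rm od}$ is a sum of copies of $V$ and $L_{\rm ev}$ is the image of $\operatorname{Lie}\tilde K$ in $\mathfrak{gl}(L_{\rm od})$. Then $\tilde K$ acts on $L$ by automorphisms.*

*Proof.* It suffices to show that $\tilde K$ acts trivially on
$$Y=\operatorname{Hom}_{\operatorname{Lie}\tilde K}(V\otimes V,L_{\rm ev}).$$
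The Lie algebra acts trivially on $Y$, so $p$ divides $\langle\mu,\alpha^\vee\rangle$ for every weight $\mu$ of $Y$ and every root $\alpha$.

By (F2), $x\otimes x^-$ generates $V\otimes V$ over the Lie algebra. Hence $\mu+\lambda+w_0\lambda\in\Phi_0$. If $\alpha$ is not in a component $G_2$, applying this to $\mu$ and $s_\alpha\mu$ gives $|\langle\mu,\alpha^\vee\rangle|\le2$. So $\langle\mu,\alpha^\vee\rangle=0$.

On a component $G_2$ we have $\lambda+w_0\lambda=0$. There $\mu$ is a root or zero and is divisible by $p$, so it is zero. Thus all weights of $Y$ vanish, and $Y$ is trivial. ∎

**End of the proof of Theorem 1.1.** The algebras in (a), (b) and (d) are known to be simple; see [BGL, BZ, E1, E2, E3]. The matrix families are algebraic, since the corresponding classical groups act on them by conjugation. The other algebras in (a), (b) and (d) are algebraic by Lemma 7.1.

For (c), simplicity is checked as in characteristic zero. A nonzero graded ideal of $\operatorname{gr}L$ contains $V$, by transitivity and irreducibility. It then contains $\operatorname{gr}_0L=[V,\operatorname{gr}_1L]$. The monomial spanning sets show that $[V+\operatorname{gr}_0L,\operatorname{gr}L]=\operatorname{gr}L$.

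To see that these algebras are algebraic, note that the degree zero part is the Lie algebra of $GL_n$, $SL_n$ or $SO_n$, which acts by automorphisms. The rest of the even part is spanned by elements $X$ of three kinds:

- $\xi^J\partial_l$ with $|J|\ge3$;
- $\xi^JD_{jl}$ with $|J|\ge2$ and $j,l\notin J$;
- Hamiltonian fields of monomials of degree at least $4$.

Each satisfies $X^2=0$ and $X(f)X(g)=0$ for all $f,g\in\Lambda$. So $1+tX$ is an automorphism of $\Lambda$. It acts on $W$ by
$$1+t\operatorname{ad}X+\tfrac12t^2(\operatorname{ad}X)^2,$$
which preserves $L$. Differentiating at $t=0$ gives $\operatorname{ad}X\in\operatorname{Lie}G$. ∎

**Proof of Corollary 1.2.** Let $\mathfrak g$ be the Lie superalgebra of a smooth supergroup, and let $G_0$ be the identity component of its even part. We construct a $G_0$-stable subnormal series of $\mathfrak g$.

Let $\mathfrak b\neq0$ be a $G_0$-stable subalgebra. If $\mathfrak b$ is not perfect, pass to $[\mathfrak b,\mathfrak b]$. If it is perfect, it has finitely many maximal ideals, because its quotient by their intersection is a sum of nonabelian simple algebras. The connected group $G_0$ preserves each of them, and we pass to one.

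The factors of the resulting series are abelian or simple. On each simple factor, the even inner derivations come from $\operatorname{Lie}G_0$, so the factor is algebraic. The Jordan–Hölder theorem gives one inclusion.

Conversely, let $L$ be simple and algebraic. Then $(G,\operatorname{Lie}G\oplus L_{\rm od})$ is a Harish-Chandra pair. By Masuoka's theorem [M], every such pair comes from an affine algebraic supergroup. This supergroup is smooth because $G$ is, and $L$ is an ideal of its Lie superalgebra. ∎

**Proof of Corollary 1.3.** We may assume $p>0$. Let $L_{\rm ev}$ be a quotient of $\operatorname{Lie}\tilde K$, and take $y\in\operatorname{Lie}\tilde K$. The derivation $(\operatorname{ad}y)^p-\operatorname{ad}y^{[p]}$ of $L$ vanishes on $L_{\rm ev}$. By Schur's lemma it acts on $L_{\rm od}$ by a scalar $c$.

It then acts on $[L_{\rm od},L_{\rm od}]\ne0$ by $2c$, so $c=0$. Thus $L_{\rm od}$ is a restricted module. By (F2) and Lemma 7.1, $L$ is algebraic, and Theorem 1.1 applies. ∎
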